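# Foulkes' conjecture in a nearly linear range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foulkes conjectured in 1950 that $S^a(S^bV)$ embeds equivariantly in $S^b(S^aV)$ whenever $a\le b$. For general $a$ this was known for $b\ge a(a-1)$. We prove it for $b\ge Ca(\log a)^{30}$, where $C$ is an absolute constant.

## 1. Introduction

Lecouvey [Le] studies plethysms of Weyl characters of the classical groups and decomposes them explicitly for power sums and for symmetric and exterior squares. Beyond squares, basic positivity questions are open already for $GL(V)$. The best known is Foulkes' conjecture [F].

We work over $\mathbb C$, and logarithms are to base 2. For a partition $\mu$ of $kl$, let $F_\mu(k,l)$ be the multiplicity of the Schur module $S_\mu V$ in $S^k(S^lV)$. It is independent of $V$ once $\dim V$ is at least the number of rows of $\mu$. The conjecture states that for $a\le b$ and every $\mu\vdash ab$,
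$$F_\mu(a,b)\le F_\mu(b,a).\tag{1}$$
Put
$$D(\mu)=|\mu|-\mu_1,\qquad t(\mu)=|\mu|-\mu_1-\mu_2 .$$

### Previous results

- The conjecture holds for $a=2$ (Thrall [T]), $a=3$ (Dent–Siemons [DS]), $a=4$ (Müller–Neunhöffer [MN] with McKay [Mc]), $a=5$ (Cheung–Ikenmeyer–Mkrtchyan [CIM]) and $a=6$ (OpenAI [O1]).
- Equality holds in (1) if $t(\mu)=0$ (Hermite reciprocity), and if $D(\mu)\le a\le b$ (Manivel [Ma]; see also Bowman–Paget [BP]).
- Brion [Br] proved the conjecture for $b$ sufficiently large in terms of $a$. The best range known for general $a$ is $b\ge a(a-1)$. It was obtained by OpenAI [O2] in 2026, by proving that the canonical Foulkes–Howe map is surjective there.

### New results

**Main Theorem.** *There is an absolute constant $C$ such that, for all $a\ge2$, all $b\ge Ca(\log a)^{30}$ and every finite-dimensional $V$, there is a $GL(V)$-equivariant injection*
$$S^a(S^bV)\hookrightarrow S^b(S^aV).$$

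The conjectured threshold $b=a$ is therefore correct up to a polylogarithmic factor. Taking $V$ to be an irreducible representation of a reductive group, we see that in this range $(h_b\circ h_a-h_a\circ h_b)\circ\chi$ is a nonnegative combination of Weyl characters for every Weyl character $\chi$. In particular this holds for the stabilized plethysms of [Le].

We do not prove the full conjecture, and we have not optimized the exponent 30. Nor do we claim that the canonical map has maximal rank throughout our range. We use that map only for some $\mu$ and compare multiplicities directly for the others. The theorem follows from three results.

**Theorem A.** *If $b\ge a\ge2$ and $t(\mu)\le b-a+2$, then (1) holds.*

**Theorem B.** *There is an absolute constant $c>0$ such that (1) holds whenever $a\geq 2$, $b\ge100a$ and $D(\mu)\le ca^2/(\log a)^2$.*

**Theorem C.** *Let $a$ be sufficiently large and put $L=\lceil\log a\rceil$. If $aL^2\le b\le a^2$, $D(\mu)\ge a^2/L^3$ and $t(\mu)\ge aL^{30}$, then (1) holds.*

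*Proof of the Main Theorem.* By [O2] we may assume $b<a(a-1)$. Choosing $C$ large, we may therefore assume that $a$ is large and $b\ge2aL^{30}$. If Theorem A does not apply to $\mu$, then $t(\mu)\ge aL^{30}$. If Theorem B does not apply, then $D(\mu)\ge a^2/L^3$. If neither applies, Theorem C does. ∎

Several ingredients have precedents. Differentiating a polynomial that vanishes on products of linear forms is also the starting point of [O2]. The use of Borel–Weil theory in Lemma 4.1 follows [Br, Ma]. The relations in Lemma 4.2 are of the kind underlying Brill's classical equations. Cutting diagrams into blocks of columns and evaluating tableau polynomials at special points are techniques used, for example, in [BIP].

## 2. Standard facts

A sum of partitions is taken row by row, so it corresponds to the union of their multisets of columns. We write $K_{\lambda,\gamma}$ for Kostka numbers, and $S^\eta W=\bigotimes_iS^{\eta_i}W$.

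**(F1)** We have $F_\mu(a,b)\le K_{\mu,(b^a)}\le\dim S_\mu\mathbb C^a$. We therefore always assume that $\mu$ has at most $a$ rows.

**(F2)** If $\eta$ dominates $\rho$, then $S^\eta W$ embeds in $S^\rho W$. Call an integer vector *balanced* if its entries differ by at most 1. It follows that balanced weights have the largest multiplicity in $S_\lambda\mathbb C^B$.

**(F3)** If $F_{\lambda'}(k',a)>0$, then $F_{\lambda+\lambda'}(k+k',a)\ge F_\lambda(k,a)$. To see this, multiply highest weight vectors in the domain $\operatorname{Sym}(S^aV)$.

**(F4)** Consider polynomials in vectors $\ell_1,\dots,\ell_B\in\mathbb C^a$. A highest weight vector of weight $\lambda$ has total degree $\lambda_i$ in the $i$-th coordinates and is invariant under adding multiples of earlier coordinates to later ones. Let $H_{\lambda,\gamma}$ be the space of those that have degree $\gamma_j$ in $\ell_j$. If $\lambda$ has at most $a$ rows, then $\dim H_{\lambda,\gamma}=K_{\lambda,\gamma}$, and the $\mathfrak S_B$-invariants of $H_{\lambda,(a^B)}$ have dimension $F_\lambda(B,a)$.

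Any filling of the diagram of $\lambda$ with content $\gamma$ gives an element of $H_{\lambda,\gamma}$, the product of its *column minors*. The minor of a column with entries $j_1,\dots,j_h$ is the determinant of the first $h$ coordinates of $\ell_{j_1},\dots,\ell_{j_h}$.

## 3. Proof of Theorem A

We use the vanishing theorem for Koszul modules of Aprodu, Farkas, Papadima, Raicu and Weyman [AFPRW, Theorem 1.3], in its dual form:

> Let $\dim E=n\ge3$, and let $\phi:\Lambda^2E\to E'$ be a linear map that kills no nonzero decomposable vector. For $k\ge n-1$, the sequence $S^kE\to E\otimes S^{k-1}E\to E'\otimes S^{k-2}E$ is exact. Here symmetric powers are viewed as symmetric tensors, and the second map applies $\phi$ to the first two factors.

Take for $E$ the polynomials in one variable of degree at most $a$, and for $\phi$ the Wronskian. Two independent polynomials have nonzero Wronskian, so the case $k=a$ gives the following.

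**Lemma 3.1.** *Let $f(z_1,\dots,z_a)$ have degree at most $a$ in each variable and be symmetric in $z_2,\dots,z_a$. If $(\partial_1-\partial_2)f$ vanishes on $z_1=z_2$, then $f$ is symmetric in all its variables.*

Let $V=\mathbb C^a$. The canonical map sends a form $T$ of degree $a$ on $S^bV$ to $T(\ell_1\cdots\ell_b)$, which is symmetric and of degree $a$ in each $\ell_j\in V$. It suffices to show that this map is injective on the $\mu$-isotypic component.

Suppose it is not. Choose a nonzero highest weight form $T$ on $S^bV$, of least possible degree $r\le a$, that vanishes on all products $P=\ell_1\cdots\ell_b$ and whose weight $\nu$ satisfies $t(\nu)\le b-a+2$.

The first partial derivatives of the module generated by $T$ span a quotient of $S_\nu V^*\otimes S^bV$. By Pieri's rule, the diagrams of its constituents are contained in $\nu$. By minimality of $r$, no nonzero element of this span vanishes on all products. Hence the differential $dT_P$ is not identically zero on products.

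For $I\subseteq\{1,\dots,b\}$ and $y\in V$, put
$$w_I(y,\ell)=dT_P\Big(y^{|I|}\prod_{j\notin I}\ell_j\Big).$$
If $|I|\le1$, then $w_I=0$, because $T$ vanishes on products. If $|I|=b$, then $w_I\ne0$, because the powers $y^b$ span $S^bV$. Let $m\ge2$ be the least size of a set $I$ with $w_I\neq0$. By symmetry, every $w_I$ with $|I|=m$ is nonzero, and each is a highest weight vector of weight $\nu$.

Let $|I|=m$ and $i\in I$. The derivative of $w_I$ with respect to $y$ in the direction $\ell_i$ is $m\,w_{I\setminus i}=0$. Thus
$$w_I\text{ depends on }y\text{ only modulo }\operatorname{span}(\ell_i:i\in I).\tag{2}$$
For distinct $i,j\in I$, set $\ell_j=\ell_i+\varepsilon y$ and let $\varepsilon\to0$. By (2),
$$w_I=0\quad\text{when }\ell_i=\ell_j.\tag{3}$$

Let $U\subseteq V$ be the plane of the first two coordinates, and call the other coordinates *transverse*. Take $I=I'\sqcup\{1,2\}$ of size $m$. A generic pair $\ell_1,\ell_2$ can be moved into $U$ by the coordinate changes in (F4). So $w_I$ stays nonzero when we restrict to $\ell_1,\ell_2\in U$.

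Choose a monomial of this restriction. Its total transverse degree is $t(\nu)$, and by (2) the vector $y$ accounts for $m$ of it. Among the $b-m$ vectors $\ell_j$ with $j\notin I$, at least $b-t(\nu)\ge a-2$ therefore contribute no transverse coordinate. Relabel so that $\ell_3,\dots,\ell_a$ are among them.

Then $w_I$ stays nonzero for $\ell_i=(1,z_i,0,\dots,0)$, $1\le i\le a$. Fix $y$ and the other $\ell_j$ so that it is a nonzero polynomial in $z_1,\dots,z_a$. For distinct $i,j\le a$, put
$$u_{ij}=(z_i-z_j)\,w_{I'\cup\{i,j\}},$$
and put $u_{ii}=0$. Each $u_{ij}$ has degree at most $r\le a$ in each variable. The identity
$$(z_i-z_j)\ell_k+(z_j-z_k)\ell_i+(z_k-z_i)\ell_j=0$$
gives $u_{ij}+u_{jk}+u_{ki}=0$. Hence $u_{ij}=f_i-f_j$, where $f_i=\frac1a\sum_ju_{ij}$.

The polynomial $f_1$ is symmetric in $z_2,\dots,z_a$, and exchanging $z_1$ and $z_2$ turns it into $f_2$. By (3), $(z_1-z_2)^2$ divides $f_1-f_2$. So $f_1$ satisfies the hypothesis of Lemma 3.1 and is symmetric. This gives $u_{12}=0$, contradicting $w_I\ne0$. ∎

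## 4. Proof of Theorem B

Write $D=D(\mu)$ and $\lambda=(\mu_2,\mu_3,\dots)\vdash D$. The case $D=0$ is trivial, so by decreasing $c$ we may assume that $a$ is large. Put $s=16\lfloor a/(64\log a)\rfloor$, and take $c$ so small that
$$D\le s^2/16.$$
By Theorem A we may assume $t(\mu)>a$. Since $\mu$ has at most $a$ rows, this implies $\lambda\supseteq(2,2)$.

Let $W=\mathbb C^a$ and $V=\mathbb C\oplus W$. Write $\langle M\rangle$ for the multiplicity of $S_\lambda W$ in a $GL(W)$-module $M$. Define
$$X=\operatorname{Sym}(S^2W\oplus S^3W\oplus\dots\oplus S^aW)=\bigoplus_\alpha X_\alpha .$$
Here $\alpha$ runs over partitions with parts in $[2,a]$, and $X_\alpha=\bigotimes_jS^{m_j}(S^jW)$, where $m_j$ is the number of parts of $\alpha$ equal to $j$. Let $X_{\le k}$ be the sum of the $X_\alpha$ for which $\alpha$ has at most $k$ parts.

### 4.1 A lower bound for $F_\mu(b,a)$

**Lemma 4.1.** *If $b\ge4k$, then $F_\mu(b,a)\ge\langle X_{\le k}\rangle$.*

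*Proof.* On $\operatorname{Proj}\operatorname{Sym}V$, let $\mathcal R$ be the kernel of $V\otimes\mathcal O\to\mathcal O(1)$. By Bott's theorem, for $n\ge\nu_1$ the bundle $S_\nu\mathcal R(n)$ has space of sections $S_{(n,\nu)}V$ and no higher cohomology.

Let $J\subset\operatorname{Sym}(S^aV)$ be the ideal of the $a$-th Veronese embedding, and let $\mathcal N^*$ be its conormal bundle. This bundle has a filtration with quotients $S^i\mathcal R(-i)$, $2\le i\le a$. Since $J$ is generated by its quadrics $J_2$, for each $j\le k$ there is a surjection of homogeneous bundles
$$S^j(J_2)\otimes\mathcal O(ab-2aj)\longrightarrow (S^j\mathcal N^*)(ab).$$

The representation $S^j(J_2)$ is polynomial of degree $2aj$. So every composition factor of the source has the form $S_\nu\mathcal R(ab-|\nu|)$ with $|\nu|\le2aj\le ab/2$. The same then holds for the kernel and the target, and Bott's theorem applies to all these factors.

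It follows that the map is surjective on sections. Thus $(J^j/J^{j+1})_b$ surjects onto $H^0((S^j\mathcal N^*)(ab))$. It also follows that the multiplicity of $S_\mu V$ in this space of sections is $\langle S^j(S^2W\oplus\dots\oplus S^aW)\rangle$. Sum over $0\le j\le k$. ∎

From now on $k=25a$.

### 4.2 An upper bound for $F_\mu(a,b)$

Let $A$ be the ring of $\mathfrak S_a$-invariant polynomials on
$$\Big\{(z_1,\dots,z_a)\in(W^*)^a:\ \sum_i z_i=0\Big\}.$$
Setting the first basis vector of $V$ equal to 1 embeds $S^a(S^bV)$ in the symmetric polynomials on $(W^*)^a$. A highest weight vector of weight $\mu$ becomes a $GL(W)$-highest weight vector of weight $\lambda$ that is invariant under simultaneous translation of the $z_i$. It is therefore determined by its image in $A$, and so
$$F_\mu(a,b)\le\langle A\rangle .$$

For $f\in S^jW$, let $p(f)=\sum_if(z_i)$ be the corresponding power sum of degree $j$. Classically, the symmetric polynomials in $a$ vectors are spanned by products of at most $a$ power sums. They are generated as a ring by the power sums of degree at most $a$ [W, Ch. II]. Power sums of degree 1 vanish in $A$. So $f\mapsto p(f)$ defines a surjection $\pi:X\to A$, and every power sum of degree $j$ lies in $\pi(X_{\le j})$.

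Let $\mathcal K$ and $\mathcal Q$ be the kernel and cokernel of $\pi:X_{\le k}\to A$. By Lemma 4.1, it suffices to prove $\langle\mathcal Q\rangle\le\langle\mathcal K\rangle$. We compare both with
$$\Sigma=\langle X_{\le2a}\otimes S_{(a,2)}W\rangle .$$

### 4.3 The kernel is large

**Lemma 4.2.** $\langle\mathcal K\rangle\ge\Sigma/a$.

*Proof.* For $w\in W$, let $e_j(w)$ be the $j$-th elementary symmetric function of $w(z_1),\dots,w(z_a)$. For every $q\in S^2W$,
$$\sum_{i=0}^a(-1)^i\,p(qw^i)\,e_{a-i}(w)=\sum_lq(z_l)\prod_j\big(w(z_j)-w(z_l)\big)=0 .$$
Expand the $e_j$ by Newton's formulas, set $p(w)=0$, and regard the other power sums as formal generators. The left side then defines an equivariant linear map
$$R:S^2W\otimes S^aW\to\operatorname{Sym}\Big(\bigoplus_{j\ge2}S^jW\Big).$$

Generators of degree $a+1$ do not occur, since they are multiplied by $e_1=0$. The term with a generator of degree $a+2$ is, up to sign, the multiplication map, which kills the summand $S_{(a,2)}W$. Hence
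$$R(S_{(a,2)}W)\subseteq X_{\le a}\cap\ker\pi .$$

Let $2\le u<v\le a$ with $u+v=a+2$. The component of $R(q\otimes w^a)$ in $S^uW\otimes S^vW$ is
$$(-1)^{a+1}\Big(\frac1v\,qw^{u-2}\otimes w^v+\frac1u\,w^u\otimes qw^{v-2}\Big).$$
We claim that this component is nonzero, and hence injective, on $S_{(a,2)}W$. By functoriality it suffices to check this for binary forms in $x,y$. There the projection to $S_{(a,2)}$ is the transvectant
$$f\otimes g\mapsto f_{xx}g_{yy}-2f_{xy}g_{xy}+f_{yy}g_{xx}.$$
For $w=x$ and $q=y^2$, it sends the expression in parentheses to $2a\,x^{a-2}\ne0$.

Let $X^{u,v}$ be the sum of the $X_\beta\subseteq X_{\le2a}$ for which $\beta$ has no part equal to $u$ or $v$. Multiplication gives a map $X^{u,v}\otimes S_{(a,2)}W\to\mathcal K$. It is injective, as one sees from its component of degree one in each of $S^uW$ and $S^vW$.

A partition $\beta$ contributing to $\Sigma$ has at most $\sqrt{2D}$ distinct parts. It therefore avoids at least one of the $\lceil a/2\rceil-1$ disjoint pairs $\{u,v\}$. Summing over the pairs gives $\Sigma\le a\langle\mathcal K\rangle$. ∎

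### 4.4 The cokernel is small

**Lemma 4.3.** $\langle\mathcal Q\rangle\le\Sigma/a$.

*Proof.* Consider a product of at most $a$ power sums. If its factors of degree greater than $a$ have total degree at most $24a$, it lies in $\pi(X_{\le25a})$. Therefore
$$\langle\mathcal Q\rangle\le\sum_{\alpha,\theta}\langle X_\alpha\otimes S^\theta W\rangle .\tag{4}$$
In this sum $\alpha$ has at most $a$ parts, all parts of $\theta$ exceed $a$, $|\theta|>24a$, and $|\alpha|+|\theta|=D$.

*Step 1: extracting a factor $S_{(a,2)}W$.* Realize $M=X_\alpha\otimes S^\theta W$ inside $W^{\otimes D}$ as follows. Divide the tensor positions into blocks whose sizes are the parts of $\alpha$ and $\theta$. Require symmetry within each block and under exchange of equal blocks of $\alpha$.

For a set $I$ of four positions, let $\epsilon_I\in\mathbb C\mathfrak S_I$ be the central idempotent of type $(2,2)$. The element $\sum_I\epsilon_I$ is central in $\mathbb C\mathfrak S_D$. Since $\lambda\supseteq(2,2)$, it has positive trace on the Specht module of $\lambda$. So it acts on the $\lambda$-isotypic component by a nonzero scalar, and
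$$\langle M\rangle\le\sum_I\langle\epsilon_IM\rangle .$$

Let $\gamma$ consist of the parts of $\alpha$ whose blocks miss $I$. Let $\eta^0$ list the sizes of all the other blocks after removing $I$. Then
$$\epsilon_IM\subseteq X_\gamma\otimes S^{\eta^0}W\otimes(S_{(2,2)}W)^{\oplus2}.$$
The largest part $j$ of $\eta^0$ is at least $a$, because $\theta$ has either at least five parts or a part exceeding $6a$. Now $S^j$ embeds in $S^{j-a}\otimes S^a$, and Pieri's rule gives
$$S_{(2,2)}\otimes S^a=S_{(a+2,2)}\oplus S_{(a+1,2,1)}\oplus S_{(a,2,2)}\hookrightarrow S_{(a,2)}\otimes S^2 .$$
Hence
$$\langle\epsilon_IM\rangle\le2\,\langle X_\gamma\otimes S^\eta W\otimes S_{(a,2)}W\rangle,$$
where $\eta$ is obtained from $\eta^0$ by replacing $j$ with the two parts $j-a$ and $2$. Its size is
$$N=N(\gamma)=D-|\gamma|-a-2\ge22a .$$

All but at most six parts of $\eta$ exceed $a$, so $\eta$ has at most $N/a+6\le2N/a$ parts. It therefore dominates every partition $\rho\vdash N$ with parts at most $a/2$.

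For a given $\gamma$ there are at most $a^4$ choices of $\alpha$, at most $(a^2)^{N/a+2}$ choices of $\theta$, and at most $a^8$ choices of $I$. By (4) and (F2),
$$\langle\mathcal Q\rangle\le\sum_\gamma2a^{2N/a+16}\min_\rho\,\langle X_\gamma\otimes S^\rho W\otimes S_{(a,2)}W\rangle .\tag{5}$$
Here $\gamma$ has at most $a$ parts, $N=N(\gamma)\ge22a$, and $\rho\vdash N$ has parts at most $a/2$.

*Step 2: averaging over $\rho$.* Fix $N$ with $22a\le N\le D$, and write $N=2sr+N_0$ with $6s\le N_0<8s$. Then $r\le D/(2s)\le s/32$.

Any $\gamma$ with $N(\gamma)=N$ has at most $2D/s\le s/8$ parts of size at least $s/2$. Consequently:

- at least $s/4$ of the pairs $\{s-i,\ s+i\}$, $1\le i\le s/2$, contain no part of $\gamma$;
- at least one of the pairs $\{2s+i,\ N_0-2s-i\}$, $1\le i<s$, contains no part of $\gamma$.

Form $\rho$ from $r$ such pairs of the first kind and one of the second. There are at least $\binom{s/4}r$ choices. Each $\rho$ is a partition of $N$ into distinct parts, all smaller than $6s\le a/2$ and none occurring in $\gamma$. So $X_\gamma\otimes S^\rho W=X_\beta$, where $\beta=\gamma\cup\rho$ has at most $a+2r+2\le2a$ parts.

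Conversely, such a $\beta$ has at most $D/s\le s/16$ parts exceeding $s$. For fixed $N$, it therefore arises from at most $s\binom{s/16}r$ pairs $(\gamma,\rho)$. Bounding each minimum by an average, we find that the minima in (5) with $N(\gamma)=N$ have sum at most
$$s\binom{s/16}r\binom{s/4}r^{-1}\Sigma\ \le\ s\,4^{-r}\,\Sigma\ \le\ 256\,s\,2^{-N/s}\,\Sigma\ \le\ 256\,a^{1-4N/a}\,\Sigma .$$
The last step uses $s\le a/(4\log a)$. Thus
$$\langle\mathcal Q\rangle\le512\,\Sigma\sum_{22a\le N\le D}a^{17-2N/a}\le512\,a^{-25}\,\Sigma\le\Sigma/a .\qquad∎$$

Lemmas 4.2 and 4.3 give $\langle\mathcal Q\rangle\le\langle\mathcal K\rangle$. Hence
$$F_\mu(a,b)\le\langle A\rangle\le\langle X_{\le25a}\rangle\le F_\mu(b,a),$$
which proves Theorem B. ∎

## 5. A lower bound for plethysm coefficients

In the rest of the paper $a$ is sufficiently large, $L=\lceil\log a\rceil$, and all columns have height at most $a$. Asymptotic notation refers to $a\to\infty$ and is uniform in all other parameters.

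Call a collection of columns *rich* if

- its columns of height at least 2 contain at least $a^2/L^6$ boxes, and
- its columns of height at least 3 contain at least $aL^{27}$ boxes.

For $\tau\in\mathfrak S_B$, write $\ell_\tau=(\ell_{\tau(1)},\dots,\ell_{\tau(B)})$. The next lemma says that a rich collection supplies enough highest weight vectors to distinguish all $B!$ orderings of $B$ generic vectors.

**Lemma 5.1.** *Let $aL^2\le B\le5aL^2$. Every rich collection has a subcollection, forming a partition $\kappa$, with the following property. For every balanced $\delta\in\mathbb N^B$ with sum $|\kappa|$, there are $g_\sigma\in H_{\kappa,\delta}$, indexed by $\sigma\in\mathfrak S_B$, such that*
$$\det\big(g_\sigma(\ell_\tau)\big)_{\sigma,\tau\in\mathfrak S_B}$$
*is a nonzero polynomial in $\ell_1,\dots,\ell_B$.*

*Proof.* We construct vectors $\ell_1,\dots,\ell_B$ over a field of positive characteristic, independent of $\delta$. For each balanced $\delta$ we then construct $g\in H_{\kappa,\delta}$, with integer coefficients, such that
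$$g(\ell_\tau)\ne0\iff\tau=1.\tag{6}$$
This suffices. Applying (6) to permutations of $\delta$ and renaming the variables gives $g_\sigma\in H_{\kappa,\delta}$ with $g_\sigma(\ell_\tau)\ne0$ exactly when $\tau=\sigma$. The determinant is then an integer polynomial with a nonzero specialization.

The vectors will lie in $m$ generic planes. A few columns will force $\tau$ to permute the planes, and the other columns will test cross-ratios within each plane.

*Step 0: parameters.* The heights from 3 to $a$ are covered by at most $L$ intervals $[h,2h)$ with $h=3\cdot2^i$. Choose the largest $h$ for which the columns with heights in $[h,2h)$ contain at least $aL^{26}$ boxes. Let $\kappa$ consist of all columns of the collection with heights in $[2,2h)$. The taller columns contain at most $aL^{27}$ boxes, so $|\kappa|\ge a^2/(2L^6)$. Put
$$m=100h+L^{11},\qquad z=\lfloor B/m\rfloor,\qquad d=|\kappa|/B .$$
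Then
$$m\le101a,\qquad L^{-11}\le\frac hm\le\frac1{100},\qquad \frac{L^2}{102}\le z\le\frac{5a}{L^9},\qquad d\ge\frac a{10L^8}.$$
In particular $z=o(d)$. Partition $\{1,\dots,B\}$ into $m$ *classes*, each of size $z$ or $z+1$.

*Step 1: the vectors.* Choose a prime $q$ with $2(z+1)\le q\le4(z+1)$. For $z'\in\{z,z+1\}$, Stirling's formula shows that $\mathbb P^1(\mathbb F_q)$ has at least $2^{3q/4}$ subsets of size $z'$.

A nontrivial element of $PGL_2(\mathbb F_q)$ fixes at most two points, so it preserves at most $2^{(q+3)/2}$ subsets. The group has order less than $q^3$. Hence there are at least $2^{q/2}\ge m$ orbits of $z'$-subsets with trivial stabilizer.

We can thus label each class $c$ bijectively by a set $Z_c\subset\mathbb P^1(\mathbb F_q)$, so that the sets $Z_c$ have trivial stabilizers and are pairwise projectively inequivalent. Let $(\xi_j:\eta_j)$ be the label of the index $j$. Take vectors $u_c,v_c$, each with $a$ coordinates, all coordinates being independent indeterminates over $\mathbb F_q$. Put
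$$\ell_j=\xi_ju_c+\eta_jv_c\qquad(j\in c).$$

*Step 2: detecting the classes.* Let $M=\lceil aL^{26}/(2h)\rceil$. We claim that there are sets $C_1,\dots,C_M$, each of at most $h$ indices, such that:

1. each $C_i$ contains at most two indices from any class;
2. each set of at least $z$ indices that is not contained in a class meets some $C_i$ in at least three indices;
3. each index lies in at most $\sqrt a$ of the $C_i$.

Choose the $C_i$ independently. For each one, draw $h$ indices uniformly with replacement, and discard the draws from every class that is hit at least three times. Property 1 then holds.

For property 2 it suffices to treat sets $Y$ of size $z$. Put $s=z-\max_c|Y\cap c|\ge1$. There are at least $zs(z-2)$ ordered triples of distinct elements of $Y$ that do not lie in a single class.

Consider the event that three specified draws give a specified such triple, while all the other draws avoid $Y$ and the classes of the triple. Its probability is at least $B^{-3}(1-4(z+1)/B)^h\ge\frac12B^{-3}$. These events are disjoint, so
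$$\Pr\big(|C_i\cap Y|\ge3\big)\ge\binom h3\frac{zs(z-2)}{2B^3}=\Omega\Big(\frac{s\,h^3}{m^2B}\Big).$$
Multiplying this bound by $M$ gives $\Omega(sL^2)$. So $Y$ violates property 2 with probability $e^{-\Omega(sL^2)}$. There are at most $mB^{2s+1}=e^{O(sL)}$ sets $Y$ with a given $s$. Hence property 2 holds with probability $1-o(1)$.

The number of times a given index is drawn is binomial with mean at most $L^{24}$. It exceeds $\sqrt a$ with probability at most $(eL^{24}/\sqrt a)^{\sqrt a}$. So property 3 also holds with probability $1-o(1)$, which proves the claim.

The diagram $\kappa$ has at least $M$ columns of height at least $h$. Write $C_1,\dots,C_M$ into $M$ of them. These columns contain $O(aL^{26})=o(|\kappa|)$ boxes.

*Step 3: testing cross-ratios.* Order each class $c$. Using formal brackets $[ij]$, to be evaluated as $2\times2$ determinants, define
$$G_c=\prod_{(i,j,k,l)}\ \prod_{\omega\in\mathbb F_q\setminus\{\omega_{ijkl}\}}\big([ij][kl]-\omega\,[ik][jl]\big).$$
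The outer product runs over quadruples of consecutive elements of $c$, and $\omega_{ijkl}$ is the value of $[ij][kl]/([ik][jl])$ at their labels. Lift the coefficients $\omega$ to integers.

On a list of distinct points of $\mathbb P^1(\mathbb F_q)$, the polynomial $G_c$ is nonzero exactly when all consecutive cross-ratios agree with those of $Z_c$. This happens exactly when the list is projectively equivalent to the ordered set $Z_c$.

All bracket monomials of $G_c$ have the same number $e_c\le2qz$ of brackets. Each index occurs the same number of times in all of them, and that number is at most $4q$.

Cut each column not used in Step 2 into as many disjoint pairs of boxes as possible. This yields at least $|\kappa|/4$ pairs, with fewer than $m$ in any one column. Assign the classes cyclically to these pairs, column by column. Pairs in the same column receive different classes, and each class receives at least $\lfloor dz/4\rfloor\ge2qz$ pairs. Reserve exactly $e_c$ of the pairs assigned to $c$ for the brackets of $G_c$.

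*Step 4: filling the other boxes.* Call a box *free* if it was neither filled in Step 2 nor reserved in Step 3. So far each index is used at most $\sqrt a+4q=o(d)$ times. Hence more than $|\kappa|/2$ boxes are free, and we can fill them so that the total content, including the brackets, is $\delta$. Every box now has a well-defined class, and each class occupies at most $(z+1)(d+1)\le2|\kappa|/m$ boxes.

Call a free box *bad* if its class occurs elsewhere in its column. Choose a filling with the fewest bad boxes, and suppose that a box $x$ is bad. At most $4h|\kappa|/m$ boxes have a class that occurs in the column of $x$. At most $4h|\kappa|/m$ boxes lie in a column containing the class of $x$. Since $8h/m<1/2$, some free box is of neither kind. Exchanging its entry with that of $x$ reduces the number of bad boxes, a contradiction. So no box is bad.

*Step 5: the polynomial $g$.* Expand $\prod_cG_c$ into bracket monomials. For each monomial, write its brackets into the reserved pairs of the corresponding classes, and take the product of the column minors. Let $g$ be the sum of these products, with the coefficients from the expansion. Then $g\in H_{\kappa,\delta}$.

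Suppose $g(\ell_\tau)\ne0$. The minors of the $M$ columns from Step 2 divide $g$, and any three vectors of one class are dependent. So for every class $c$, the set $\tau^{-1}(c)$ meets each $C_i$ in at most two indices. By property 2 it is contained in a class. These $m$ sets cover all $m$ classes, so $\tau$ permutes the classes.

Now let $\tau$ be any permutation that permutes the classes. For $i,j\in c$, the wedge $\ell_{\tau(i)}\wedge\ell_{\tau(j)}$ equals $u_{\tau(c)}\wedge v_{\tau(c)}$ times the determinant of the two labels. Therefore
$$g(\ell_\tau)=\Gamma_\tau\prod_cG_c\big((\xi_{\tau(j)},\eta_{\tau(j)})_{j\in c}\big),$$
where $\Gamma_\tau$ is the product of the column minors with each reserved pair of class $c$ replaced by $u_{\tau(c)},v_{\tau(c)}$.

By Steps 1 and 3, the product of the $G_c$ is nonzero exactly when $\tau=1$. In $\Gamma_1$, each column takes one vector, or two independent vectors, from each of several different generic planes. So $\Gamma_1\ne0$, and (6) follows. ∎

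**Proposition 5.2.** *Let $aL^2\le B\le5aL^2$, and let $\lambda\vdash aB$ have at most $a$ rows. Suppose that the columns of $\lambda$ contain a rich collection and, disjoint from it, the columns of a possibly empty partition $\nu$. Then*
$$F_\lambda(B,a)\ge\frac{\dim S_\nu\mathbb C^B}{(aB+B)^B}>0 .$$

*Proof.* Take $\kappa$, $\delta$ and $g_\sigma$ as in Lemma 5.1. The vector $\gamma=(a-\delta_j)_j$ is nonnegative and balanced. Consider the linear map
$$H_{\lambda-\kappa,\gamma}\longrightarrow\big(H_{\lambda,(a^B)}^{\mathfrak S_B}\big)^{\oplus B!},\qquad f\longmapsto\Big(\sum_\tau g_\sigma(\ell_\tau)f(\ell_\tau)\Big)_\sigma .$$
It is injective because the determinant in Lemma 5.1 is nonzero. So $B!\,F_\lambda(B,a)\ge K_{\lambda-\kappa,\gamma}$.

The module $S_{\lambda-\kappa}\mathbb C^B$ has at most $\binom{aB+B}B$ weights, and by (F2) the weight $\gamma$ has the largest multiplicity. Since $\lambda-\kappa-\nu$ is a partition, Weyl's dimension formula gives $\dim S_{\lambda-\kappa}\mathbb C^B\ge\dim S_\nu\mathbb C^B$. Finally, $B!\binom{aB+B}B\le(aB+B)^B$. ∎

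## 6. Proof of Theorem C

By (F1), it suffices to prove the stronger inequality
$$F_\mu(b,a)\ge\dim S_\mu\mathbb C^a .$$
Put $B_0=aL^2$. List the columns of $\mu$ from left to right. Define the *head* to be the shortest initial segment containing at least $aB_0$ boxes. It has at least $B_0$ columns and fewer than $aB_0+a$ boxes.

### Step 1: reducing the outer degree

From the columns outside the head, remove blocks of the following kinds for as long as possible.

1. A block of $a$ columns of height 1. Its shape $(a)$ occurs in $S^1(S^aV)$.
2. A block of $2a$ columns of height 2. Its shape $(2a,2a)$ occurs in $S^4(S^aV)$. This follows from Hermite reciprocity, since the binary quartic has invariants of degrees 2 and 3, and hence of degree $a$.
3. A block of columns of height at least 3 containing $aB'$ boxes, for an integer $B'\in[B_0,2B_0]$. Such a block is rich, so its shape occurs in $S^{B'}(S^aV)$ by Proposition 5.2.

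A block of the third kind exists whenever the remaining columns of height at least 3 contain $3aB_0$ boxes or more. Indeed, among any $a$ columns, some nonempty subfamily has size divisible by $a$, and that size is at most $a^2$. Collect such subfamilies until their total size first reaches $aB_0$.

At the end, fewer than $3aB_0+5a$ boxes remain outside the head. Together with the head they form a partition $\lambda\vdash aB$ with $B_0\le B\le5B_0$. By (F3),
$$F_\mu(b,a)\ge F_\lambda(B,a).\tag{7}$$

### Step 2: choosing a rich collection

Let $N_r$ be the number of boxes in the columns of the head that have height at least $r$. These columns form either the whole head or all the columns of $\mu$ of height at least $r$. Hence
$$N_1\ge aB_0,\qquad N_2\ge a^2/L^3,\qquad N_3\ge aL^{30}.$$

Let $\mathcal P$ consist of the columns of the head whose position is divisible by $L^2$. Let $\nu$ be formed by the other columns of the head. For any finite nonincreasing sequence $x_j\in[0,a]$,
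$$L^{-2}\sum_jx_j-a\ \le\ \sum_{L^2\mid j}x_j\ \le\ L^{-2}\sum_jx_j .\tag{8}$$
The lower bound shows that $\mathcal P$ is rich. The upper bound shows that $\nu$ keeps at least half of each $N_r$, so
$$|\nu|\ge aB_0/2,\qquad D(\nu)\ge a^2/(4L^3),\qquad t(\nu)\ge aL^{30}/6 .\tag{9}$$
By (7) and Proposition 5.2,
$$F_\mu(b,a)\ge\frac{\dim S_\nu\mathbb C^B}{(10a^2L^2)^B}.\tag{10}$$

### Step 3: the gain in passing from $\mathbb C^a$ to $\mathbb C^B$

By the hook-content formula,
$$G:=\log\frac{\dim S_\nu\mathbb C^B}{\dim S_\nu\mathbb C^a}=\sum_{(i,j)\in\nu}\log\frac{B+j-i}{a+j-i}\ \ge\sum_{(i,j)\in\nu}\log\frac{B+j}{a+j}.\tag{11}$$
Row $i$ contributes to the last sum
$$\sum_{k=a+1}^B\log\Big(1+\frac{\nu_i}k\Big)\ge(B-a)\log\Big(1+\frac{\nu_i}B\Big).$$

Put $x_2=a^2/L^4$, $x_3=aL^{29}$ and $x_1=|\nu|-x_2-x_3\ge a^2$. By (9), the vector $(x_1,x_2,x_3,0,\dots)$ majorizes $\nu$. Since $\log(1+x/B)$ is concave, Karamata's inequality gives
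$$G\ge(B-a)\log\frac{x_1x_2x_3}{B^3}\ge(B-a)\log(a^2L^{18}).\tag{12}$$

We need a second estimate. Let $N$ be the number of boxes in the first $B_0$ columns of $\mu$. By (8), $\nu$ has at least $N/2$ boxes in its own first $B_0$ columns. Each contributes at least $\log\frac{2B_0}{a+B_0}\ge\frac12$ to (11). Thus
$$G\ge N/4.\tag{13}$$

### Step 4: the loss in passing from $\mu$ to $\nu$

Write $\mu=\nu+\rho+\rho'$, where $\rho$ consists of the columns of $\mathcal P$ among the first $B_0$ columns of $\mu$. By (8), $|\rho|\le N/L^2$, so
$$\dim S_\rho\mathbb C^a\le a^{N/L^2}.$$
All columns of $\rho'$ lie beyond the first $B_0$ columns of $\mu$. So $\rho'$ has at most $N/B_0$ rows, each of length at most $ab\le a^3$. Hence
$$\dim S_{\rho'}\mathbb C^a\le(a^3+1)^{aN/B_0}\le a^{4N/L^2}.$$
Since $S_\mu$ embeds in $S_\nu\otimes S_\rho\otimes S_{\rho'}$, inequality (13) gives
$$\log\frac{\dim S_\mu\mathbb C^a}{\dim S_\nu\mathbb C^a}\le\frac{5N}L\le\frac{20\,G}L .$$

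Combine this with (12). Since $\log(a^2L^{18})=O(L)$, for large $a$ we obtain
$$\log\frac{\dim S_\nu\mathbb C^B}{\dim S_\mu\mathbb C^a}\ge\Big(1-\frac{20}L\Big)\Big(1-\frac1{L^2}\Big)B\log(a^2L^{18})\ge B\log(a^2L^{17}).$$
With (10), this yields
$$F_\mu(b,a)\ge(L^{15}/10)^B\,\dim S_\mu\mathbb C^a\ge\dim S_\mu\mathbb C^a .$$
This proves Theorem C and completes the proof of the Main Theorem. ∎
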